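\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\Ric}{\operatorname{Ric}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}
\title{The positive energy theorem for static backgrounds\\ near Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

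\begin{abstract}
We show that a static vacuum metric which is close to the Euclidean one outside a bounded domain has least mass among all metrics of non-negative scalar curvature with the same boundary data, provided their boundary is not hidden behind a neck. There is no restriction on the dimension $n\ge3$, on the topology, or on the distance of the competing metric from the background. This proves Bartnik's static minimisation conjecture for nearly Euclidean strictly convex domains, and so for all small geodesic balls.
\end{abstract}

\tableofcontents

\section{Introduction}

A positive energy theorem identifies a ground state. Euclidean space is one \cite{SY79,Witten,SY17,BW}. Hyperbolic space is another: Chru\'sciel and Delay \cite{CD} deduced this from the asymptotically Euclidean theorem by replacing the metric locally with the model (see \cite{HKLZ} for the present status). Both metrics are static and maximally symmetric. Static vacuum metrics, which are the critical points of the energy, come in infinite-dimensional families once boundary data are allowed to vary \cite{ACD,Miao03}. Our purpose is to show that, for vanishing cosmological constant, a whole open set of them are ground states.

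The question goes back to Bartnik \cite{Bartnik89}. Let $\Sigma$ be a closed manifold with a metric $\gamma$ and a function $H$. An \emph{extension} of $(\gamma,H)$ is an asymptotically Euclidean (AE) manifold $(M,g)$ with boundary $\Sigma$ such that
\[
 R(g)\ge0\,,\qquad g|_{T\Sigma}=\gamma\,,\qquad H_g\le H\,,
\]
where the mean curvature $H_g$ of $\Sigma$ is taken with respect to the normal pointing into $M$. The \emph{Bartnik mass} of a compact domain with boundary data $(\gamma,H)$ is the infimum of the masses of those extensions in which $\Sigma$ is outer-minimising; compare \cite{Bray,Jauregui}. A metric $g_0$ is \emph{static vacuum} if
\[
 V_0\Ric(g_0)=\nabla^2V_0\,,\qquad \Delta V_0=0
\]
for some function $V_0>0$.

\begin{conjecture}[Bartnik]\label{conj}
The Bartnik mass of a domain with non-negative scalar curvature is attained by a unique extension, which is static vacuum.
\end{conjecture}

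This is false without restrictions on the domain \cite{MS,AJ}. A minimiser, if it exists, is static \cite{Corvino,AJ}. Static vacuum extensions of nearly Euclidean data were constructed by Miao \cite{Miao03}, Anderson \cite{Anderson}, and An and Huang \cite{AH}, and Wiygul \cite{Wiygul} used such extensions to estimate the Bartnik mass of small spheres. As far as we know, the only static metrics which have been shown to minimise among all extensions are the Euclidean metric and, by the Penrose inequality \cite{HI,Bray}, the Schwarzschild metrics. We prove the conjecture for an open set of domains:

\begin{theorem}\label{T1}
Let $n\ge3$ and let $\Omega\subset\R^n$ be a bounded domain whose boundary is smooth and has positive definite second fundamental form. There is $\eps>0$ such that, for every smooth metric $g_\Omega$ on $\overline\Omega$ with
\[
 R(g_\Omega)\ge0\,,\qquad \|g_\Omega-\delta\|_{C^8}\le\eps\,,
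\]
the Bartnik mass of $(\Omega,g_\Omega)$ is attained by a static vacuum extension. This extension is the only minimiser up to isometry.
\end{theorem}

Rescaling normal coordinates, we obtain:

\begin{corollary}
In a Riemannian manifold of dimension $n\ge3$ with non-negative scalar curvature, Conjecture~\ref{conj} holds for all sufficiently small geodesic balls about any given point.
\end{corollary}

Theorem~\ref{T1} follows from a positive energy theorem relative to static backgrounds, in which neither convexity nor a sign of the background mass is needed. From now on $\Omega\subset\R^n$ is a bounded connected open set with smooth boundary $\Sigma$ and connected complement. Given $(M,g)$ with boundary $\Sigma$, put $N=\Omega\cup_\Sigma M$. We call $(M,g)$ \emph{$K$-visible} if
\begin{equation}\label{vis}
 \int_\Omega z^2\,dy\le K\Big(\int_\Omega|\partial z|^2\,dy+\int_M|\nabla z|^2\,dv\Big)
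\end{equation}
for all compactly supported Lipschitz functions $z$ on $N$. This is a lower bound on the capacity of $\Omega$. Like the outer-minimising condition, it prevents one from lowering the mass by hiding $\Sigma$ behind a small neck. The weighted norms $\|\cdot\|_k$ below are defined in Section~\ref{sdef}.

\begin{theorem}\label{T2}
Given $\Omega$ and $K$, there is $\eps>0$ with the following property. Let $(g_0,V_0)$ be a smooth static vacuum pair on $\R^n\setminus\Omega$ with
\[
 \|g_0-\delta\|_6+\|V_0-1\|_6\le\eps\,.
\]
Then every $K$-visible extension $(M,g)$ of the boundary data of $g_0$ satisfies
\[
 m(g)\ge m(g_0)\,.
\]
Equality holds only if $(M,g)$ is isometric to $(\R^n\setminus\Omega,g_0)$, by a map which is the identity on $\Sigma$.
\end{theorem}

\begin{remark}
Only the background is close to Euclidean space. The manifold $M$ need not be spin or orientable, and $\eps$ does not depend on $(M,g)$.
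\end{remark}

\begin{remark}
Our results stop short in two directions. They say nothing about data far from the Euclidean ones, and we have not proved the analogue with a negative cosmological constant, for instance for the static metrics of \cite{ACD}.
\end{remark}

The proof reduces Theorem~\ref{T2} to the ordinary positive energy theorem. We construct a map $x:N\to\R^n$ whose components have minimal graphs. Where $x$ is nearly an isometry we subtract $g_0-\delta$ from the metric, so that the background becomes flat. The errors made are at most $\eps$ times a quantity $\cD$ which measures the distance of $g$ from the background, including the capacity of the set where $x$ is not a good chart. The positive energy theorem, applied to the graphs, gains a fixed multiple of $\cD$. This is Proposition~\ref{P}, which may be useful elsewhere. What remains is a term linear in $g-g_0$, and the static equations show that it is negligible.

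The scalar curvature identity for graphs is due to Schoen and Yau \cite{SY81}. Working on the set where canonical coordinates are nearly isometric is the idea of Dong and Song \cite{DS}. Minimal graphs were used as such coordinates, together with the conformal Laplacian, by Wang and Zhang \cite{WZ} in their proof of stability of the positive mass theorem. The new points here are the subtraction of a curved background and an estimate precise enough to give the exact minimum.

\section{Definitions, notations and conventions}\label{sdef}

\subsection{Asymptotically Euclidean manifolds}

Throughout,
\[
 a=\frac{4(n-1)}{n-2}\,,\qquad \tau_0=\frac n2-\frac34\,,\qquad
 \|u\|_k=\sup\sum_{j\le k}(1+|y|)^{\tau_0+j}|\partial^ju|\,.
\]
We write $u=O_k(|y|^{-\tau})$ if $\partial^ju=O(|y|^{-\tau-j})$ for $j\le k$.

A smooth connected Riemannian manifold is AE if its scalar curvature is integrable and it is the union of a compact set and of one end, on which $g-\delta=O_3(|y|^{-\tau})$ for some $\tau>(n-2)/2$. We may and do take $\tau\le\tau_0$; then $\tau$ is not an integer. Dropping a positive constant factor, the mass is
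\[
 m(g)=\lim_{\rho\to\infty}\int_{|y|=\rho}(\partial_jg_{ij}-\partial_ig_{jj})\,dS^i\,.
\]
It is independent of the chart \cite{Bartnik86}. We use the positive energy theorem in the following form.

\begin{theorem}[\cite{SY79,SY17,BW}]\label{PET}
An AE manifold of dimension $n\ge3$, without boundary and with non-negative scalar curvature, has non-negative mass.
\end{theorem}

We denote by $\dot H^1$ the completion of the compactly supported Lipschitz functions in the norm $\|\nabla z\|_{L^2}$. The letters $c,C$ stand for positive constants which depend only on $n$, and in Section~\ref{spos} also on $\Omega$ and $K$.

\subsection{Smoothing at the boundary}

Let $(g_0,V_0)$ be as in Theorem~\ref{T2}. Extend it smoothly to $\R^n$, increasing the norms by at most a factor $C$. The extended pair is not static in $\Omega$, and its scalar curvature there need not have a sign. The following is standard; compare \cite{Jauregui}.

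\begin{lemma}\label{Lsmooth}
Let $(M,g)$ be an extension of the boundary data of $g_0$. There are smooth AE metrics $g_j$ on $N$, equal to $g_0$ on $\Omega$ and with $R(g_j)\ge0$ on $M$, such that $m(g_j)\to m(g)$. They converge to $g$ uniformly on $M$, and smoothly on compact subsets of its interior.
\end{lemma}

\begin{proof}
Choose a bounded, strictly superharmonic function $z$ on $M$, with rapidly decaying Laplacian, which vanishes on $\Sigma$ and has negative normal derivative there. Multiplying $g$ by $(1+sz)^{4/(n-2)}$ with $s>0$ small, we arrange $R(g)>0$ and $H_g<H_{g_0}$.

Let $d$ be the $g_0$-distance from $\Omega$. The metric $g_1=(1-e^{-1/d})^{4/(n-2)}g_0$ continues $g_0|_\Omega$ smoothly and has positive scalar curvature for small $d>0$. For small $d_0$, a $C^2$-small change of $g$ near $\Sigma$ makes its boundary metric equal to that of $\{d=d_0\}$ in $g_1$, and preserves both strict inequalities. The gluing theorem \cite[Theorem~5]{BMN} now joins $g$ smoothly to $g_1$. It makes a uniformly small change in a thin collar, and loses arbitrarily little scalar curvature. Finally we identify $\{0\le d\le d_0\}\cup M$ with $M$ by a nearly isometric diffeomorphism.
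\end{proof}

\section{Minimal graphs}

For a function $f$ on $(N,g)$ put
\[
 W=\sqrt{1+|\nabla f|^2}\,,\quad F=\frac{\nabla f}W\,,\quad A=\frac{\nabla^2f}W\,,\quad
 \bar g=g+df^2\,,\quad H_g(f)=\div F=\operatorname{tr}_{\bar g}A\,.
\]
Thus $\bar g$, $A$ and $H_g(f)$ are the metric, the second fundamental form and the mean curvature of the graph of $f$ in $N\times\R$. Its volume element is $W\,dv$.

\begin{lemma}\label{Lexist}
There is $t=t(n)\in(0,\frac12)$ such that every AE manifold without boundary carries smooth functions $x^1,\dots,x^n$ with
\[
 H_g(tx^i)=0\,,\qquad dx^i-dy^i=O_2(|y|^{-\tau})\,.
\]
\end{lemma}

\begin{proof}
Write $r=|y|$. We have $H_g(ty^i)=O(r^{-1-\tau})$. Inverting the constant-coefficient linearisation at infinity gives $f_*=ty^i+O_3(r^{1-\tau})$ with $H_g(f_*)=O(r^{-1-2\tau})$.

Let $\sigma=\min(2\tau,n-\frac32)>1$, and define $\beta$ on $[r_0,\infty)$ by
\[
 \frac{\beta'}{\sqrt{1+\beta'^2}}=-\Big(\frac{r_0}r\Big)^\sigma\,,\qquad \beta(\infty)=0\,.
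\]
Then $\beta''=\sigma|\beta'|(1+\beta'^2)/r$. For the graph of $f_*+\beta$, with $r_0$ large,
\[
 |dr|^2_{\bar g}\le\frac{1+Ct}{1+\beta'^2}\,,\qquad
 \operatorname{tr}_{\bar g}\nabla^2r\ge\frac{n-1-Ct}r\,.
\]
Hence
\[
 WH_g(f_*+\beta)\le-\frac{|\beta'|}r(n-1-\sigma-Ct)+O(r^{-1-2\tau}+r^{-1-\tau}|\beta'|)\,.
\]
This is negative if $t$ is small, depending only on $n$, and $r_0$ is large. Similarly $f_*-\beta$ is a strict subsolution.

Let $f_\rho$ solve $H_g(f_\rho)=0$ on the region bounded by $\{r=\rho\}$, with boundary values $f_*$. It exists for large $\rho$: the maximum principle bounds its height, mean-convexity of the boundary bounds its gradient there, and the gradient estimates of \cite{Spruck} apply. Since $\beta'(r_0)=-\infty$, the maximum of $f_\rho-f_*-\beta$ over $r_0\le r\le\rho$ is not attained at $r=r_0$. With the same argument from below, $|f_\rho-f_*|\le\beta$ for $r\ge r_0$. The maximum principle then bounds $f_\rho$ on the compact core.

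By the interior gradient estimate a subsequence converges to a global solution $f=f_*+O(r^{1-\sigma})$. Rescaled gradient and Schauder estimates give the decay of the derivatives, and we set $x^i=f/t$.
\end{proof}

We fix this $t$. The next lemma is the only place where Theorem~\ref{PET} is used. It will be important that the graph need not be exactly minimal, and that the error is quadratic in its mean curvature.

\begin{lemma}\label{Lgraph}
Let $(N,g)$ be an AE manifold without boundary. Suppose that outside a compact set $g$ is Euclidean and $f$ is linear, and that $W\le2$ on the support of $H=H_g(f)$. Then for every $\eta>0$ there is a Lipschitz function $u\ge0$, equal to $1$ outside a compact set, such that
\begin{equation}\label{graphineq}
 \int\Big(|du|^2_{\bar g}+\tfrac12|A|^2_{\bar g}u^2+R(g)u^2\Big)W\,dv\le\eta+C\int H^2u^2\,dv\,.
\end{equation}
\end{lemma}

\begin{proof}
The metric $\bar g$ is Euclidean outside a compact set. Let $I$ be the infimum of
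\[
 E(u)=\int\big(a|du|_{\bar g}^2+R(\bar g)u^2\big)W\,dv
\]
over Lipschitz functions equal to $1$ outside a compact set. We claim that $I\le0$.

Suppose that $I>0$. Then $E\ge0$ on compactly supported functions. So on each large ball there is a positive solution $u_\rho$ of $a\bar\Delta u=R(\bar g)u$ with boundary value $1$. In the Euclidean region its spherical means are $\alpha_\rho-\beta_\rho r^{2-n}$. Since $E(u_\rho)\ge I$ is a constant multiple of the flux of $u_\rho$, the $\beta_\rho$ are bounded away from zero. Positivity of $u_\rho$ bounds them above. By Harnack's inequality a subsequence converges to a positive solution $u=1-\beta r^{2-n}+O(r^{1-n})$ with $\beta>0$. Then $u^{4/(n-2)}\bar g$ is scalar-flat and has negative mass, contradicting Theorem~\ref{PET}.

We may therefore choose $u\ge0$ with $E(u)\le\eta$. The Gauss equation and the Jacobi equation for vertical translations give
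\[
 R(\bar g)=R(g)+|A|_{\bar g}^2+H^2+2W\bar\Delta W^{-1}+2F(H)\,.
\]
Integrating by parts and completing a square,
\[
 \int u^2(W\bar\Delta W^{-1})\,W\,dv\ge-\int|du|_{\bar g}^2\,W\,dv\,.
\]
Moreover
\[
 \int F(H)u^2W\,dv=-\int H\big(Hu^2W+F(u^2W)\big)dv\,.
\]
On the support of $H$ the metrics $g$ and $\bar g$ are uniformly equivalent and $|dW|\le C|A|$. Since $a-2\ge2$, Young's inequality gives \eqref{graphineq}.
\end{proof}

\section{Localised removal of the background}\label{srem}

In this section $b=\delta+k$ is a smooth metric on $\R^n$, with coordinates $x^i$, such that
\begin{equation}\label{backg}
 R(b)=0\,,\qquad \|k\|_2\le\eps\,,\qquad H_b(tx^i)=0\quad(i=1,\dots,n)\,,
\end{equation}
with $\eps$ small depending on $n$. Further, $(N,g)$ is any AE manifold without boundary with $R=R(g)\ge0$. The map $x:N\to\R^n$ is given by Lemma~\ref{Lexist}, with arbitrary additive constants. We put $r=\sqrt{1+|x|^2}$.

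Choose a regular value $s_0\in(\frac15,\frac14)$ of $|g-x^*\delta|_g$ and let
\[
 \cG=\{|g-x^*\delta|_g<s_0\}\,.
\]
This set contains a neighbourhood of infinity, and $x$ is a local diffeomorphism on it. We do not claim that $x$ is injective on $\cG$. Nevertheless the derivatives $\partial_i$ and the density $dx$ are globally defined there, and one can integrate by parts. Tensors on $\R^n$ are identified with their pull-backs, and we set
\[
 h=g-b\quad\text{on }\cG\,.
\]
Since $\partial_i(x^i/r^2)\ge(n-2)/r^2$, we have Hardy's inequality
\begin{equation}\label{hardy}
 \int\frac{z^2}{r^2}\le C\int|\nabla z|^2\qquad\text{for $z\in\dot H^1$ vanishing outside $\cG$.}
\end{equation}

We measure the distance of $g$ from $b$ by
\begin{equation}\label{defD}
 \cD=\inf\Big\{\int_\cG\big(|\nabla v|^2+(|\partial h|^2+R)v^2\big)dv:\ v=0\text{ outside }\cG,\ 1-v\in\dot H^1\Big\}\,.
\end{equation}
The minimiser $\varphi$ satisfies $\Delta\varphi=(|\partial h|^2+R)\varphi$ on $\cG$ and $0\le\varphi\le1$, and it tends to $1$ at infinity. Let $\chi$ be a fixed smooth function of $\varphi$, with values in $[0,1]$, equal to $0$ for $\varphi\le\frac58$ and to $1$ for $\varphi\ge\frac34$. On $\cK=\{\varphi\ge\frac12\}$ put
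\[
 \cQ=|\partial h|^2+R+|\nabla\varphi|^2+r^{-2}\big(|h|^2+(1-\varphi)^2\big)\,,
\]
and put $\cQ=0$ elsewhere. As $\chi=1$ for $\varphi\ge\frac34$,
\begin{equation}\label{chi}
 r^{-2}(1-\chi)+r^{-1}|\partial\chi|+|\partial\chi|^2\le C\cQ\quad\text{on }\cK\,.
\end{equation}

\begin{lemma}\label{LQ}
For all $z\in\dot H^1$,
\begin{equation}\label{Qest}
 \int\cQ\le C\cD\,,\qquad \int_\cK(\cQ+r^{-2})z^2\le C\int_\cG|\nabla z|^2\,.
\end{equation}
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{hardy} applied to $\varphi|h|$ and to $\varphi(1-\varphi)$. For the second, multiply the equation for $\varphi$ by $\varphi z^2$, with $z$ compactly supported. This gives
\[
 \int_\cG\big(|\nabla\varphi|^2+(|\partial h|^2+R)\varphi^2\big)z^2\le4\int_\cG|\nabla z|^2\,.
\]
The remaining terms are bounded by applying \eqref{hardy} to $\varphi z$.
\end{proof}

\begin{proposition}\label{P}
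There are $\eps,c>0$, depending only on $n$, such that
\begin{equation}\label{main}
 m(g)-m(b)\ge c\,\cD+L\,,\qquad L:=\int\chi\,\langle\Ric(b),h\rangle_b\,dv_b\,.
\end{equation}
\end{proposition}

\begin{proof}
For large $\rho$ let $\zeta$ be a fixed cut-off function of $r/\rho$, equal to $1$ for $r\le\rho$ and to $0$ for $r\ge2\rho$. Define a metric on $N$ by
\[
 g'=g-\chi k-(1-\zeta)h\,.
\]
It equals $g$ outside $\cK$ and is Euclidean for $r\ge2\rho$. On $\cG$,
\[
 e':=g'-\delta=\zeta h+(1-\chi)k\,.
\]
We will apply Lemma~\ref{Lgraph} to $g'$ and $tx^i$. Below, $o(1)$ refers to $\rho\to\infty$ with $g$ fixed, and $\mathcal A=\{\rho\le r\le2\rho\}$.

\smallskip\noindent\emph{Step 1: mean curvature.}
On $\cK\cap\{r\le\rho\}$ we have
\[
 \partial g'=\partial h+\xi\,,\qquad \xi=(1-\chi)\partial k-k\,\partial\chi\,,\qquad |\xi|\le C\eps\,\cQ^{1/2}\,.
\]
Let $\mathsf B(g)\partial g$ be any expression linear in $\partial g$, with coefficients which are smooth functions of $g$. Then
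\begin{align}
 Y_{\mathsf B}&:=\mathsf B(g')\partial g'-\mathsf B(g)\partial g+\chi\,\mathsf B(b)\partial b\nonumber\\
 &=\big(\mathsf B(g')-\mathsf B(g)\big)\partial h+\big((1-\chi)\mathsf B(g')-\mathsf B(g)+\chi\mathsf B(b)\big)\partial k-\mathsf B(g')\,k\,\partial\chi\nonumber\\
 &=O(\eps r^{-\tau_0}\cQ^{1/2})\,.\label{YB}
\end{align}
The mean curvature $H_g(tx^i)$ has this form, and it vanishes for both $g$ and $b$. So $H'=H_{g'}(tx^i)$ is supported in $\cK\cap\{r\le2\rho\}$, and
\begin{equation}\label{Hest}
 |H'|\le C\eps\,\cQ^{1/2}\ \text{ for }r\le\rho\,,\qquad H'=O(\rho^{-\tau-1})\ \text{ on }\mathcal A\,.
\end{equation}

\smallskip\noindent\emph{Step 2: scalar curvature.}
In coordinates,
\[
 R(g)\sqrt{\det g}=\partial_j\big(\mathsf B^j(g)\partial g\big)+\mathsf C(g)(\partial g,\partial g)\,,
\]
with $\mathsf C$ symmetric and bilinear in its last two arguments. Since $R(b)=0$, on $\cK\cap\{r\le\rho\}$ we get
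\[
 R(g')\sqrt{\det g'}-R\sqrt{\det g}=\partial_jY_{\mathsf B^j}+Z\,,
\]
where
\[
 Z=\mathsf C(g')(\partial g',\partial g')-\mathsf C(g)(\partial g,\partial g)+\chi\,\mathsf C(b)(\partial k,\partial k)-\partial_j\chi\,\mathsf B^j(b)\partial k\,.
\]
The terms quadratic in $\partial h$ cancel up to $O(\eps|\partial h|^2)$. Taylor's formula and \eqref{chi} then give
\[
 Z=-\chi\big(2\,\mathsf C(b)(\partial k,\partial h)+D\mathsf C(b)[h](\partial k,\partial k)\big)+O(\eps\cQ)\,.
\]
The bracket is the linearisation at $b$ of the first-order Einstein--Hilbert Lagrangian. Hence it equals $-\langle\Ric(b),h\rangle_b\sqrt{\det b}$ plus the divergence of a field of size $O(|\partial k||h|)$. We absorb $\chi$ times this field into the divergence term, at a cost $O(\eps\cQ)$. The result is the global formula
\begin{equation}\label{Rprime}
 R(g')dv'=\zeta R\,dv+\zeta\chi\langle\Ric(b),h\rangle_b\,dv_b+\big(\partial_j(\zeta Y^j)+O(\eps\cQ)+\cE\big)dx\,.
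\end{equation}
Here $Y$ is supported in $\cK$ and is $O(\eps r^{-\tau_0}\cQ^{1/2})$. The term $\cE$ is supported in $\mathcal A$ and is defined there by \eqref{Rprime}, with the term $O(\eps\cQ)$ omitted.

On $\mathcal A$ we have $g'=\delta+\zeta h$, so
\[
 \int_{\mathcal A}R(g')dv'=-\big(m(g)-m(b)\big)+o(1)\,.
\]
The integrals over $\mathcal A$ of the other terms in \eqref{Rprime} are $o(1)$, because $R$ is integrable and $2\tau>n-2$. Thus
\begin{equation}\label{Eest}
 \cE=O(\rho^{-\tau-2})\,,\qquad \int\cE\,dx=-\big(m(g)-m(b)\big)+o(1)\,.
\end{equation}

\smallskip\noindent\emph{Step 3: the inequality on each graph.}
Fix $i$, and let $u=u_i$ be given by Lemma~\ref{Lgraph} for $(g',tx^i)$ with $\eta=1/\rho$. Let $W$ and $A_i$ refer to this graph, and put
\[
 W_\infty=\sqrt{1+t^2}\,,\qquad G=\int_\cG|\nabla u|^2\,.
\]
By \eqref{Qest},
\begin{equation}\label{uest}
 \int\cQ\,(1+u^2)+\int_\cK\frac{(u-1)^2}{r^2}\le C(\cD+G)\,.
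\end{equation}
On $\cK$ we have $r^{-1}|W-W_\infty|+|\partial W|\le C\cQ^{1/2}$. We integrate \eqref{Rprime} against $u^2W$, and use \eqref{uest} and $|\Ric(b)|\le C\eps r^{-2}$ to estimate the terms:
\begin{gather*}
 \Big|\int\zeta Y^j\partial_j(u^2W)\,dx\Big|+\eps\int\cQ u^2\le C\eps(\cD+G)\,,\\
 \int\chi|\Ric(b)|\,|h|\,|u^2W-W_\infty|\le C\eps(\cD+G)\,,\\
 \int|\cE|\,|u^2W-W_\infty|\le O(\rho^{\frac{n-2}2-\tau})\,(1+G)=o(1)(1+G)\,.
\end{gather*}
Similarly, \eqref{Hest} gives $\int H'^2u^2\le C\eps^2(\cD+G)+o(1)(1+G)$.

On $\cG$ the graph metric is uniformly equivalent to $g$. So for small $\eps$ and large $\rho$, the left-hand side of \eqref{graphineq} absorbs all the terms involving $G$. Summing over $i$ and using \eqref{Eest},
\begin{equation}\label{gain}
 c\,\Gamma\le nW_\infty\big(m(g)-m(b)-L\big)+C\eps\cD+o(1)\,,
\end{equation}
where
\[
 \Gamma=\sum_i\int_\cG\big(|\nabla u_i|^2+(|A_i|^2+\zeta R)u_i^2\big)\,.
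\]

\smallskip\noindent\emph{Step 4: $\Gamma$ controls $\cD$.}
Up to bounded factors, the components of the $A_i$ are the Christoffel symbols of $g'$ in the coordinates $x$. Hence
\[
 |\partial e'|\le C\sum_i|A_i|\quad\text{on }\cG\,.
\]
Let $\theta:\R\to[0,1]$ be a cut-off function, equal to $1$ on $[0,\frac1{20}]$ and to $0$ on $[\frac1{10},\infty)$. On $\cG$ put
\[
 v=\theta(|e'|)\,\min(1,u_1,\dots,u_n)\,.
\]
Since $|g-g'|\le C\eps+o(1)$, this function vanishes near $\partial\cG$. Extended by zero, it is admissible in \eqref{defD}, and
\[
 \int|\nabla v|^2+(|\partial e'|^2+R)v^2\le C\Gamma+o(1)\,.
\]
Now $\partial h=\partial e'-\xi+\partial((1-\zeta)h)$, and the last term is $o(1)$ in $L^2$. By \eqref{hardy} applied to $v(1-\chi)$,
\[
 \int v^2|\xi|^2\le C\eps^2\int\big(|\nabla v|^2+|\nabla\chi|^2\big)\le C\eps^2(\Gamma+\cD)\,.
\]
So $\cD\le C\Gamma+C\eps^2\cD+o(1)$. Inserting this in \eqref{gain} and letting $\rho\to\infty$ proves \eqref{main}.
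\end{proof}

\section{Positivity relative to static backgrounds}\label{spos}

We begin with extensions which join smoothly to $g_0|_\Omega$.

\begin{proposition}\label{Psmooth}
Let $g_0$ be as in Theorem~\ref{T2}, with $\eps$ small. Let $g$ be a smooth AE metric on $N$, equal to $g_0$ on $\Omega$, with $R(g)\ge0$ on $M$, and satisfying \eqref{vis}. Then $m(g)\ge m(g_0)$.
\end{proposition}

\begin{proof}
Let $DR$ be the linearisation of the scalar curvature at $g_0$. Its adjoint is
\[
 DR^*V=\nabla^2V-(\Delta V)g_0-V\Ric(g_0)\,.
\]
Put $\mu=R(g_0)$ and $S=DR^*V_0$. Both vanish outside $\Omega$, and the Bianchi identity gives
\begin{equation}\label{bianchi}
 2\div S=-V_0\,d\mu\,.
\end{equation}
Let $\beta\ge0$ be the cube of a smooth defining function for $\Omega$ on $\Omega$, and zero outside. Then $|\mu|+|S|\le C\eps\beta$. We also regard $\mu$ as a function on $N$ which vanishes on $M$.

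\smallskip\noindent\emph{Step 1: a conformal change.}
Let
\[
 B(z,z')=\int_N\big(a\langle\nabla z,\nabla z'\rangle+\mu zz'\big)dv\,,\qquad B(z)=B(z,z)\,.
\]
By \eqref{vis},
\begin{equation}\label{sob}
 \|z\|_{L^{2n/(n-2)}(\Omega)}\le C\|\nabla z\|_{L^2(N)}\qquad(z\in\dot H^1)\,.
\end{equation}
So $B$ is coercive on $\dot H^1$, and there is a solution of $a\Delta w=\mu w$ with $w-1\in\dot H^1$. The source is supported in $\overline\Omega$. Hence \eqref{sob} and Stampacchia's truncation argument give $|w-1|\le C\eps$ on $\Omega$, and the maximum principle gives the same bound on $N$.

The metric $\tilde g=w^{4/(n-2)}g$ is scalar-flat on $\Omega$, has scalar curvature $w^{-4/(n-2)}R(g)\ge0$ on $M$, and satisfies
\begin{equation}\label{massconf}
 m(g)=m(\tilde g)+B(w)\,.
\end{equation}
Let $w_0$, $\tilde g_0$ and $B_0$ be the same objects for $(\R^n,g_0)$. Then $\tilde g_0$ is scalar-flat and $\|w_0-1\|_5\le C\eps$.

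\smallskip\noindent\emph{Step 2: the chart.}
For each $O\in O(n)$, the implicit function theorem in weighted H\"older spaces provides a diffeomorphism $x_O$ of $\R^n$ with $H_{\tilde g_0}(tx_O^i)=0$. The difference $x_O(y)-Oy$, and its first derivative with respect to $O$, are $O_4(\eps(1+|y|)^{1-\tau_0})$. Thus $b=(x_O)_*\tilde g_0$ satisfies \eqref{backg}, with $C\eps$ in place of $\eps$.

Let $x$ be given by Lemma~\ref{Lexist} for $\tilde g$. For $O\in O(n)$ and $p\in\R^n$ define
\[
 \pi=x_O^{-1}\circ(x-p):N\to\R^n\,.
\]
On $\Omega$ put
\[
 X=\pi-\mathrm{id}\,,\qquad \kappa=\min(|X|+|\partial X|,1)\,,\qquad \lambda^2=\int_\Omega\kappa^2\,.
\]
The number $\lambda$ is continuous in $(O,p)$ and takes its largest possible value when $|p|$ is large. We choose $(O,p)$ to minimise it.

Apply Section~\ref{srem} to $\tilde g$, $b$ and $x-p$. This gives $\cD$, $\varphi$, $\chi$, $\cK$ and $\cQ$. From now on we use $\pi$ as coordinates on $\cK$, which changes $\cQ$ by a bounded factor only. On $\cK$, background quantities and $dv_0$ are pulled back by $\pi$; we write $\mu_\pi$ for $\mu\circ\pi$ to distinguish it from $\mu$. Set
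\[
 \tilde h=\tilde g-\tilde g_0\,,\qquad h=g-g_0\,,\qquad \cD_1=\cD+\lambda^2\,.
\]

On $\Omega$ put $q=\kappa^2+(1-\varphi)^2+|\nabla\varphi|^2$. By \eqref{sob} applied to $1-\varphi$,
\[
 \int_\Omega q\le C\cD_1\,.
\]
Let $\hat X=\chi\,T(X)$, where $T$ is a fixed smooth, compactly supported map equal to the identity near $0$. We shall use the following rule:
\begin{quote}
$(*)$\quad Let $\Psi(y,\pi,\partial\pi)$ be bounded for bounded $\partial\pi$, and suppose that it vanishes at $(\pi,\partial\pi)=(y,I)$ and is $C^2$ near there. Then on $\Omega$, $\chi\Psi$ equals the linearisation of $\Psi$ applied to $\hat X$, up to $O(q)$.
\end{quote}
Indeed, where $\chi=1$ and $\kappa$ is small this is Taylor's formula. Elsewhere $q\ge c(1+|\nabla\chi|^2)$, and both sides are $O(1+|\nabla\chi|)$, since $\partial\pi$ is bounded on $\cK\cap\Omega$.

\smallskip\noindent\emph{Step 3: counting sheets.}
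Suppose that $\psi=\partial_jY^j$ is integrable on $\R^n$ and $|Y|\le\Lambda/r$. Since $\pi$ is a chart at infinity, integration by parts and \eqref{chi} give
\begin{equation}\label{degree}
 \int_N\chi\,(\psi\circ\pi)\,|d\pi|=\int_{\R^n}\psi\,dy+O(\Lambda\cD)\,,
\end{equation}
where $|d\pi|$ is the pull-back of the Lebesgue density. If $|\psi|\le\Lambda(1+|y|)^{-n-1/2}$, the gradient of the Newtonian potential of $\psi$ provides such a $Y$, with $C\Lambda$ in place of $\Lambda$.

Take $\psi=\beta$. By $(*)$, on $\Omega$,
\[
 \chi\,(\beta\circ\pi)\,|\det\partial\pi|=\beta+\partial_j(\beta\hat X^j)+O(q)\,.
\]
As $\beta=0$ on $\Sigma$, the part of the left-hand side of \eqref{degree} coming from $\Omega$ is already $\int\beta+O(\cD_1)$. Therefore
\begin{equation}\label{sheet}
 \int_M\chi\,(\beta\circ\pi)\le C\cD_1\,.
\end{equation}

\smallskip\noindent\emph{Step 4: the conformal factor.}
Let
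\[
 w_*=1+\chi\,(w_0\circ\pi-1)\,,\qquad \omega=w-w_*\in\dot H^1\,,
\]
and put $\cP=\cQ+|\nabla\omega|^2+r^{-2}\omega^2$ on $\cK$. Then
\[
 |\partial h|^2+r^{-2}\big(|h|^2+(w-w_0)^2\big)\le C\cP\,,\qquad
 \int_\cK\cP\le C\big(\cD+\|\nabla\omega\|_{L^2}^2\big)\,,
\]
the second inequality by \eqref{Qest}.

We have $B(\omega)=-B(w_*,\omega)$. In the gradient term of $B(w_*,\omega)$ we replace $g$ by $g_0$ and integrate by parts, using $a\Delta_0w_0=\mu_\pi w_0$. This gives
\[
 B(w_*,\omega)=\int_\Omega\mu w_*\omega\,dv-\int\chi\mu_\pi w_0\,\omega\,dv_0
 +O\Big(\eps\int_\cK\cP^{1/2}\big(|\nabla\omega|+r^{-1}|\omega|\big)\Big)\,.
\]
On $\Omega$ the first two integrands differ by $O(\eps q^{1/2}|\omega|)$. On $M$ the second is $O(\eps\chi(\beta\circ\pi)|\omega|)$. By \eqref{sob}, \eqref{sheet} and \eqref{Qest},
\[
 c\|\nabla\omega\|_{L^2}^2\le B(\omega)\le C\eps\big(\cD_1^{1/2}+\|\nabla\omega\|_{L^2}\big)\|\nabla\omega\|_{L^2}\,.
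\]
Hence
\begin{equation}\label{omega}
 \|\nabla\omega\|_{L^2}^2\le C\eps^2\cD_1\,,\qquad \int_\cK\cP\le Cs^2\,,\quad\text{where }s^2:=\cD+\eps^2\lambda^2\,.
\end{equation}

\smallskip\noindent\emph{Step 5: $\lambda^2\le C\cD$.}
Applying \eqref{sob} to $\varphi|\tilde h|$, $\omega$ and $1-\varphi$, we obtain
\[
 \int_\Omega\chi^2\big(|h|^2+|\partial h|^2\big)+(1-\chi)^2+|\nabla\chi|^2\le Cs^2\,.
\]
On $\cK\cap\Omega$ we have $g_0=\pi^*g_0+h$. This identity, and the transformation law of the Christoffel symbols, give
\[
 |\partial\pi^T\partial\pi-I|+|\partial^2\pi|\le C\big(|h|+|\partial h|+\eps\kappa\big)\,.
\]
By Poincar\'e's inequality on $\Omega$, the bounded field $\chi\,\partial\pi$ is within $Cs$, in $L^2$, of a constant matrix. The estimate for $\partial\pi^T\partial\pi$ lets us take this to be an orthogonal matrix $O'$.

Let $p'^j$ be a median of $(\pi-O'y)^j$ on $\Omega$, and put $\mathscr R(y)=O'y+p'$. The functions $\chi\min((\pi-\mathscr R)^j_\pm,1)$ vanish on half of $\Omega$, and their gradients are at most $Cs$ in $L^2$. A second use of Poincar\'e's inequality gives
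\[
 \int_\Omega\min\big(|\pi-\mathscr R|+|\partial\pi-O'|,1\big)^2\le Cs^2\,.
\]
In particular $\ell:=\min(|O'-I|+|p'|,1)\le C(\lambda+s)$.

Now consider the parameters $O_1=OO'$ and $p_1=p+x_O(p')-x_{O_1}(0)$. The corresponding map is
\[
 \pi_1=\Xi\circ\mathscr R^{-1}\circ\pi\,,\qquad \Xi=x_{O_1}^{-1}\circ(x_O\circ\mathscr R+p-p_1)\,.
\]
By the estimates of Step 2, $\Xi$ is within $C\eps\ell$ of the identity in $C^2$ on a fixed neighbourhood of $\overline\Omega$. Minimality of $\lambda$ yields $\lambda\le Cs+C\eps\ell\le C\cD^{1/2}+C\eps\lambda$. Thus
\begin{equation}\label{align}
 \cD_1\le C\cD\,.
\end{equation}

\smallskip\noindent\emph{Step 6: the linear terms cancel.}
Write $\approx$ for equality up to $O(\eps\cD)$, and use $g_0$ for contractions. Put
\[
 T_0=\tfrac a2|\nabla w_0|^2g_0-a\,dw_0\otimes dw_0\,.
\]
Varying the metric in the integral $\int(Rw_0^2+a|\nabla w_0|^2)\,dv$, which is the Einstein--Hilbert action of the conformal metric, gives
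\[
 -w_0^2\Ric(\tilde g_0)=DR^*(w_0^2)+T_0+\tfrac12\mu_\pi w_0^2g_0\,.
\]
The tensor $\tilde h$ equals $w_0^{4/(n-2)}h$, plus a multiple of $g_0$, plus $O(|h||w-w_0|)$. Since $\Ric(\tilde g_0)$ is trace-free, the linear term in \eqref{main} is
\begin{equation}\label{L1}
 L\approx-\int\chi\big\langle DR^*(w_0^2)+T_0+\tfrac12\mu_\pi w_0^2g_0,\,h\big\rangle\,dv_0\,.
\end{equation}

Next, $B(w)=B(w_*)-B(\omega)\approx B(w_*)$. We expand the gradient term of $B(w_*)$ in $h$, and apply \eqref{degree} to $a|\nabla w_0|^2\sqrt{\det g_0}$. This gives
\begin{equation}\label{L2}
 B(w)-B_0(w_0)\approx\int\chi\langle T_0,h\rangle\,dv_0+\int_\Omega\mu\big(w_*^2-w_0(y)^2\big)dv\,.
\end{equation}

Finally let $\psi=V_0-w_0^2$, so that $\|\psi\|_2\le C\eps$ and
\[
 -DR^*(w_0^2)=DR^*\psi-S\,.
\]
In coordinates, $R(g)-\mu_\pi-DR(h)$ is the divergence of a field of size $O(|h||\partial h|)$, plus $O(\cP)$. Integrating against $\chi\psi$,
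\begin{equation}\label{L3}
 \int\chi\langle DR^*\psi,h\rangle\,dv_0\approx\int\chi\psi\,\big(R(g)-\mu_\pi\big)\,dv_0\,.
\end{equation}
There is no contribution from infinity, since $\tau+\tau_0>n-2$.

Combining \eqref{main}, \eqref{massconf} and \eqref{L1}--\eqref{L3}, we obtain
\[
 m(g)-m(g_0)\ge(c-C\eps)\cD+J\,,
\]
where
\[
 J=\int\chi\Big(\psi\,\big(R(g)-\mu_\pi\big)-\big\langle S+\tfrac12\mu_\pi w_0^2g_0,h\big\rangle\Big)dv_0+\int_\Omega\mu\big(w_*^2-w_0(y)^2\big)dv\,.
\]
On $M$ we have $0\le\chi R(g)\le C\cQ$. The other terms are $O(\eps\chi\,\beta\circ\pi)$, and it is here that the static equations are used. By \eqref{sheet} and \eqref{align}, the part of $J$ coming from $M$ is $\approx0$.

On $\Omega$ we have $R(g)=\mu$ and $h=g_0-\pi^*g_0$. By $(*)$, up to $O(\eps q)$ the integrand of $J$ there is
\[
 -\psi\,\hat X(\mu)+\langle S,\mathcal L_{\hat X}g_0\rangle+\mu w_0^2\div\hat X+\mu\,\hat X(w_0^2)\,,
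\]
with all coefficients now evaluated at $y$. By \eqref{bianchi} this equals
\[
 \div\big(\mu w_0^2\hat X+2S(\hat X)\big)\,.
\]
Its integral vanishes, because $\mu$ and $S$ vanish on $\Sigma$. Hence $J\approx0$, and for small $\eps$
\begin{equation}\label{final}
 m(g)-m(g_0)\ge c\,\cD\ge0\,.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
The metrics $g_j$ of Lemma~\ref{Lsmooth} are $2K$-visible for large $j$. Proposition~\ref{Psmooth} applies to them and gives $m(g)\ge m(g_0)$.

Suppose that equality holds, and let a subscript $j$ denote the objects constructed above for $g_j$. By \eqref{final} and \eqref{align}, $\cD_j\to0$ and $\lambda_j\to0$. Since the metrics $g_j$ are uniformly equivalent, $\chi_j\to1$ in $H^1_{\rm loc}(N)$, and by \eqref{omega} $\chi_jh_j\to0$ in $L^2_{\rm loc}$.

The derivatives $\partial\pi_j$ are uniformly bounded on the support of $\chi_j$. Applying Rellich's theorem to $\chi_j$ times bounded truncations of $\pi_j$, we find that a subsequence of the $\pi_j$ converges locally in measure to a Lipschitz map $\pi$, equal to the identity on $\Omega$. As in Step 5, $\chi_j\partial\pi_j$ is bounded in $H^1$ on compact subsets of the interior of $M$. So $\pi\in W^{2,2}_{\rm loc}$ there, and $\pi^*g_0=g$. Differentiating this equation expresses $\partial^2\pi$ in terms of Christoffel symbols, so $\pi$ is a smooth local isometry on the interior of $M$.

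By \eqref{sheet}, $\beta\circ\pi=0$ on $M$. Being open on the interior of $M$, the map $\pi$ therefore sends that interior into $\R^n\setminus\overline\Omega$. Paths in this set lift, since $M$ is complete and $\pi(\Sigma)=\Sigma$. So $\pi$ is a covering of $\R^n\setminus\overline\Omega$. It has one sheet, because $M$ has one end and the end of $\R^n$ is simply connected.
\end{proof}

To deduce Theorem~\ref{T1} we need to know that outer-minimising extensions of small mass are visible.

\begin{lemma}\label{Lvis}
There are $m_*,K>0$, depending only on $\Omega$, with the following property. Let $g_\Omega$ be a smooth metric on $\overline\Omega$ with $R(g_\Omega)\ge0$ and $\frac12\delta\le g_\Omega\le2\delta$. Let $(M,g)$ be an extension of its boundary data in which $\Sigma$ is outer-minimising, with $m(g)\le m_*$. Then $(M,g)$ is $K$-visible.
\end{lemma}

\begin{proof}
By \cite{Miao02}, the metric $g_\Omega\cup g$ on $N$ is a uniform limit of smooth AE metrics of non-negative scalar curvature whose masses converge to $m(g)$. We work with one of them, close enough to the limit. Every bounded set containing $\Omega$ then has perimeter at least $c$. Proposition~\ref{P} with $b=\delta$ gives $\cD\le Cm_*$.

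Suppose that a compactly supported function $z\ge0$ has $\int_\Omega z^2\,dy=|\Omega|$ and small energy $E=\int_N|\nabla z|^2$. By the Poincar\'e and trace inequalities on $\Omega$,
\[
 |\Sigma\cap\{z\le\tfrac34\}|\le CE\,.
\]
Put $\psi=\max(\min(z,1),1-\varphi)$. The function $\varphi\psi$ vanishes outside $\cG$, has energy at most $C(\cD+E)$, and exceeds $\frac18$ on $\{\frac12<\psi<\frac34\}$.

With the metric $x^*\delta$, the set $\cG$ is immersed as a flat hypersurface in $\R^{n+1}$, so the Sobolev inequality of Michael and Simon \cite{MiS} holds on it. Hence $\{\frac12<\psi<\frac34\}$ has volume at most $C(\cD+E)^{n/(n-2)}$. By the coarea formula and the Cauchy--Schwarz inequality, there is $l\in(\frac12,\frac34)$ such that the bounded set $\Omega\cup\{\psi>l\}$ has perimeter at most
\[
 C(\cD+E)^{(n-1)/(n-2)}+CE\,.
\]
This is impossible when $m_*$ and $E$ are small. So $E\ge c$, which is \eqref{vis}.
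\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The hypersurface $\Sigma$ is star-shaped. By the theorem of An and Huang \cite{AH}, all data close to its Euclidean data in $C^{2,\alpha}\times C^{1,\alpha}$ are induced by a static vacuum pair $(g_0,V_0)$ on $\R^n\setminus\Omega$. The distance of this pair from $(\delta,1)$ in the weighted space $C^{2,\alpha}_{-\tau_0}$ is at most a constant times the distance of the data. The pair solves a gauge-fixed elliptic boundary value problem \cite{AK,AH}. By Schauder estimates it is smooth for the data of $g_\Omega$, and
\[
 \|g_0-\delta\|_6+\|V_0-1\|_6\le C\eps\,.
\]
In particular $|m(g_0)|\le C\eps$.

The Euclidean parallel hypersurfaces of $\Sigma$ foliate $\R^n\setminus\Omega$ and are mean-convex for $g_0$. So $\Sigma$ is outer-minimising, and $g_0$ is one of the extensions in the definition of the Bartnik mass.

Let $(M,g)$ be another such extension, with $m(g)\le m(g_0)$. For small $\eps$ it is $K$-visible by Lemma~\ref{Lvis}, with $K$ depending only on $\Omega$. By Theorem~\ref{T2}, $m(g)=m(g_0)$ and $(M,g)$ is isometric to the static extension.
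\end{proof}

\end{document}
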